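\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Random walks in cones: Fleming--Viot selection]{Random walks in cones with drift: The Fleming--Viot system need not select the Yaglom limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Fleming--Viot system of $N$ lattice random walks with drift, killed outside a finite union of convex cones in $\RR^d$, $d\ge2$, and identify the limit of its stationary empirical measure. For one convex cone it is the Yaglom limit. For several cones the two limits are decided by different spectral problems, and they differ already for a walk with small steps in the plane. This disproves a conjecture of Groisman and Jonckheere. We also show that the stationary killing rate exceeds its limit by $\Lambda/(\log N+(d+p+1+o(1))\log\log N)^2$, where $p$ is the exponent of the selected cone and $\Lambda$ is the principal Dirichlet eigenvalue of a truncation of that cone.
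\end{abstract}

\maketitle

\section{Introduction, results and discussion}

\subsection{Motivation}

A simple random walk on the positive integers with negative drift, killed at zero, has a continuum of quasistationary distributions (QSDs). There are two standard ways to single one out. The first is to start from a point and condition on survival up to a time $t\to\infty$. This gives the Yaglom limit. The second is the Fleming--Viot system \cite{BHM}. One runs $N$ copies of the walk, restarts each killed copy from the position of another one, waits for equilibrium, and lets $N\to\infty$.

Groisman and Jonckheere \cite[Conjecture 3.2]{GJ} conjectured that the two procedures always agree: if the driving process has a Yaglom limit, then the Fleming--Viot system is ergodic and its stationary empirical measure converges to that limit. Among processes with infinitely many QSDs, this was proved for subcritical Galton--Watson processes in \cite{AFGJ} and under Lyapunov conditions in \cite{Vi15,CV}. These arguments do not apply to a constant drift. On the half-line, Asselah and Thai \cite{AT} proved ergodicity for the biased walk, and Tough \cite{To} proved the conjecture for Brownian motion with drift.

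The multidimensional problem starts with the work of Duraj \cite{Du}. Building on \cite{DW15}, he found the exit time asymptotics and the Yaglom limit for walks with drift in convex cones. He conjectured that such walks typically have uncountably many QSDs. This is easy to confirm in our setting, and it raises the question of which QSD a large population chooses. We show that it chooses the Yaglom limit when the cone is convex, and that in general it does not.

The reason is a finite size effect. The relevant QSDs decay roughly like $e^{-h\cdot y}$ for a certain vector $h$, so $N$ particles can only fill the part of the cone where $h\cdot y\lesssim\log N$. Suppose that the cone consists of several sectors. One conditioned walker prefers the sector with the largest opening, in a spectral sense. The population prefers the sector whose \emph{truncation} has the smallest Dirichlet eigenvalue. The advantage is only of order $(\log N)^{-2}$ per unit time, but in equilibrium it decides the limit.

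The idea of a cutoff is due to Brunet and Derrida \cite{BD}, who predicted a correction of order $(\log N)^{-2}$ to the speed of one-dimensional fronts. It was proved for two models in \cite{BG} and \cite{MMQ}. Brunet, Derrida, Mueller and Munier \cite{BDMM} predicted that the cutoff lies at $\log N+3\log\log N$. This level appears rigorously in \cite{BBS,Ma}, for prepared initial conditions and times of order $(\log N)^3$. The Fleming--Viot system on the half-line is studied from this point of view in \cite{BD2}. We prove an expansion of this type for the stationary system in a cone, where the coefficient $3$ becomes $d+p+1$.

From \cite{BBS,Ma} we take the idea of weighting particles by an exponential times a Dirichlet eigenfunction. The basic martingales are the usual ones for Fleming--Viot systems, see \cite{Vi14}. The main difficulties are that the branching rate depends on the whole configuration, that there is no monotone coupling, and that nothing is known in advance about the stationary law.

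The next subsection contains the assumptions and the results. All proofs are in Section \ref{sec:proofs}.

\subsection{Assumptions and statement of results}

Let $d\ge2$ and let $X$ be the step of a random walk on $\ZZ^d$.

\medskip\noindent
\textbf{Assumption 1 (Cone):} $K=K_1\cup\dots\cup K_k$, where $k\ge1$ and the \emph{sectors} $K_j$ are nonempty open convex cones whose closures meet pairwise only at $0$. We put $E=K\cap\ZZ^d$.

\medskip\noindent
\textbf{Assumption 2 (Steps and drift):} $X$ is bounded. The function $R(g)=\EE e^{g\cdot X}$ has a critical point $h$, and $h\cdot x>0$ for all $x\in\overline K\setminus\{0\}$.

\medskip\noindent
\textbf{Assumption 3 (Communication):} The walk killed outside $K$ is irreducible on $E$. There is a constant $C$ such that any two lattice points $x,y$ of one sector are joined inside that sector by a path of positive probability with at most $C|x-y|$ steps.

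\medskip
The condition on $h$ corresponds to Assumptions 1 and 5 of \cite{Du}. Unlike \cite{Du}, we require bounded steps, but no regularity of $\partial K$. We call $h\cdot x$ the \emph{height} of $x$. By Assumption 3 the steps generate $\ZZ^d$. Hence $\Gamma=\nabla^2R(h)$ is positive definite and
\[
\lambda_*=1-R(h)>0 .
\]
Put $\mathcal A=\frac12\sum_{a,b}\Gamma_{ab}\partial_a\partial_b$. We attach two numbers to each sector.
\begin{itemize}
\item The exponent $p_j\ge1$ is the degree of homogeneity of the positive solution of $\mathcal Af=0$ in $K_j$ that vanishes on $\partial K_j$.
\item $\Lambda_j$ is the principal Dirichlet eigenvalue of $-\mathcal A$ in the bounded convex set $\Delta_j=\{x\in K_j: h\cdot x<1\}$.
\end{itemize}

Let $Q(x,y)=\PP(X=y-x)$ for $x,y\in E$, and let $\kappa=1-Q1$ be the killing probability. As usual for Fleming--Viot systems, the walk steps at rate one, so the killed semigroup is $P_t=e^{t(Q-I)}$. A QSD with rate $\lambda$ is a probability $\nu$ on $E$ with $\nu Q=(1-\lambda)\nu$. This notion is the same in discrete and in continuous time. Our first result concerns a single walker.

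\begin{thm}\label{thm:qsd}
\textup{(a)} There are uncountably many QSDs, and all have rate at most $\lambda_*$.

\textup{(b)} The QSDs with rate $\lambda_*$ form a simplex with $k$ distinct vertices $\nu_1,\dots,\nu_k$. The vertex $\nu_j$ is the only element $\nu$ of this simplex for which $e^{h\cdot y}\nu(y)$ is bounded on $E\setminus K_j$.

\textup{(c)} If $p_j<p_i$ for all $i\ne j$, then $\nu_j$ is the Yaglom limit: for every $x\in E$, $P_t(x,\cdot)/P_t1(x)\to\nu_j$ in total variation as $t\to\infty$.
\end{thm}

In the Fleming--Viot system each of $N$ particles attempts steps distributed as $X$ at rate one. If the step would leave $K$, the particle moves instead to the position of one of the other $N-1$ particles, chosen uniformly. When this chain on $E^N$ is positive recurrent, we write $m^N$ for the empirical measure under its stationary law. Then
\[
\lambda_N=\EE\, m^N(\kappa)
\]
is the long run number of killings per particle and unit time.

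In the two main theorems we assume that
\begin{equation}\label{eq:winner}
\Lambda_1<\Lambda_j\quad\text{for all }j\ge2 .
\end{equation}
This is no restriction for a convex cone. For $k\ge2$ it only excludes ties for the smallest eigenvalue, which we do not treat.

\begin{thm}[Selection]\label{thm:sel}
Assume \eqref{eq:winner}. The Fleming--Viot system is positive recurrent for all large $N$, and $\|m^N-\nu_1\|_{TV}\to0$ in probability as $N\to\infty$.
\end{thm}

\begin{thm}[Killing rate]\label{thm:rate}
Assume \eqref{eq:winner}. As $N\to\infty$,
\[
\lambda_N=\lambda_*+\frac{\Lambda_1}{\bigl(\log N+(d+p_1+1)\log\log N+O(\log\log\log N)\bigr)^2}.
\]
\end{thm}

Since $\nu_1(\kappa)=\lambda_*$, Theorem \ref{thm:rate} shows that the bias $\|\EE m^N-\nu_1\|_{TV}$ is at least of order $(\log N)^{-2}$. Comparing Theorems \ref{thm:qsd} and \ref{thm:sel} gives the following.

\begin{cor}\label{cor}
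If $K$ is convex, then $m^N$ converges to the Yaglom limit. If $\Lambda_j$ and $p_j$ have unique minimizers and these are different, then the Yaglom limit exists and does not depend on the starting point, but $m^N$ converges to another QSD.
\end{cor}

\begin{example}[A counterexample with small steps in the quadrant]
Let $\PP(X=z)$ be proportional to $e^{-z_2}$ for $z\in\{-1,0,1\}^2$. Then $h=(0,1)$ and $\Gamma$ is a multiple of the identity. Take
\[
K_1=\{\tfrac32x_2<x_1<21x_2\},\qquad K_2=\{0<x_1<\tfrac43x_2\}.
\]
In each sector, consecutive lattice rows are overlapping intervals whose ends move by a bounded amount. The points $(1,1)\in K_2$ and $(2,1)\in K_1$ are neighbours. So Assumptions 1--3 hold.

Here $p_j$ is $\pi$ divided by the opening of $K_j$. The opening of $K_2$ is larger than $\pi/4$ and that of $K_1$ is smaller, so $p_2<p_1$. The triangle $\Delta_2$ has sides $1,\frac43,\frac53$ and fits into a $\frac53\times\frac45$ rectangle. The triangle $\Delta_1$ contains the larger rectangle $(\frac32,\frac72)\times(\frac16,1)$, so $\Lambda_1<\Lambda_2$. Hence the Yaglom limit is $\nu_2$, while the Fleming--Viot system converges to $\nu_1\ne\nu_2$. Conjecture 3.2 of \cite{GJ} is therefore false.
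\end{example}

\section{Proofs}\label{sec:proofs}

Constants $c,C>0$ depend only on $K$ and the law of $X$, and may change from line to line. Functions are extended by zero outside their domain. Put $\ee(x)=e^{-h\cdot x}$. Let $\hat S_t$ be the walk that jumps by $z$ at rate $e^{h\cdot z}\PP(X=z)$, and let $G$ be its generator. This walk is driftless, with covariance $\Gamma$ per unit time.

For $D\subset\RR^d$ we write $q^D_t(x,y)$ for the transition kernel of $\hat S$ killed outside $D$, and
\[
g_t^D=q^D_t1,\qquad \delta_D(x)=\operatorname{dist}(x,D^c),\qquad q_t=q_t^K .
\]
An upper star refers to the reversed walk $-\hat S$, whose kernel is the transpose. The exponential change of measure reads, on $E$,
\begin{equation}\label{eq:tilt}
(Q-I+\lambda_*)(f/\ee)=(Gf)/\ee,\qquad P_t(x,y)=e^{-\lambda_*t}e^{h\cdot(x-y)}q_t(x,y).
\end{equation}

Let $q^0_t=\sum_jq_t^{K_j}$ and $\GG=\int_0^\infty q^0_t\,dt$. Let $B(x,y)$ be the jump rate of $\hat S$ from $x$ to $y$ if these points lie in different sectors, and $0$ otherwise. By Assumptions 1 and 2, $B$ vanishes outside $F\times F$ for a finite set $F\subset E$. Decomposing at the first or at the last change of sector gives
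\begin{equation}\label{eq:duh}
q_t=q^0_t+\int_0^tq^0_vBq_{t-v}\,dv=q_t^0+\int_0^tq_{t-v}Bq^0_v\,dv .
\end{equation}

We use two known results on driftless walks in a convex cone. First, there are positive harmonic functions $v_j$ and $v_j^*$ for $\hat S$ and $-\hat S$ killed outside $K_j$ such that, for fixed $x,y\in K_j\cap\ZZ^d$ and $t\to\infty$,
\begin{equation}\label{eq:DW}
g_t^{K_j}(x)\asymp t^{-p_j/2}\asymp g_t^{*K_j}(y),\qquad q_t^{K_j}(x,y)\sim v_j(x)v_j^*(y)\,t^{-p_j-d/2}.
\end{equation}
This is \cite[Theorems 1 and 6]{DW15}, extended to all convex cones in \cite{DW19}. Second, every nonnegative harmonic function for $-\hat S$ killed outside $K_j$ is a multiple of $v_j^*$ \cite[Theorem 4]{DRTW}. The irreducibility hypothesis of \cite{DRTW} follows from Assumption 3. Both results are stated in discrete time. They carry over because $\hat S$ is a lazy, hence strongly aperiodic, walk run at Poisson times.

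\subsection{Estimates for the driftless walk}

\begin{lemma}\label{lem:rw}
Let $D$ be open and convex, and let $t,\rho\ge1$.

\textup{(i)} $q_t^D(x,y)\le Ct^{-d/2}g^D_{t/3}(x)g^{*D}_{t/3}(y)$, and $g_t^D,\,g_t^{*D}\le C(1+\delta_D)/\sqrt t$.

\textup{(ii)} Let $J$ lie within distance $\rho$ of the union of the boundaries of $k$ convex sets. Then $\PP_x(\hat S_t\in J)\le C\rho/\sqrt t$ and $g_t^J(x)\le Ce^{-ct/\rho^2}$ for all $x$.

\textup{(iii)} For each $M$ there are $\rho_0,c,C$ with the following property. Suppose that $D$ has diameter at most $M\ell$ and contains a ball of radius $\ell/M$, that $\ell^2/M\le t\le M\ell^2$, and that $\delta_D(x),\delta_D(y)\ge\rho\ge\rho_0$. Then $q_t^D(x,y)\ge c\,\ell^{-d}(\rho/\ell)^C$.
\end{lemma}

\begin{proof}
The local limit theorem and exponential tail bounds give
\begin{equation}\label{eq:free}
\PP_0(\hat S_t=z)\le C(1+t)^{-d/2}e^{-c|z|/\sqrt{1+t}}\qquad(t\ge0),
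\end{equation}
and $\PP_0(\hat S_t=z)\ge ct^{-d/2}$ for $t\ge1$ and $|z|\le\sqrt t$.

For the first bound in (i), split the time into three equal parts. The second is the gambler's ruin estimate in the nearest supporting half-space.

In (ii), a ball of radius $\rho'\ge\rho$ contains at most $C\rho(\rho')^{d-1}$ lattice points of $J$. So \eqref{eq:free} gives the first bound. Iterating it over time intervals of length $C\rho^2$ gives the second.

For (iii), the strong Markov property at the exit time and the two free bounds show that $q^D_v(z,z')\ge cv^{-d/2}$ whenever $v\ge1$, $|z-z'|\le\sqrt v$ and $\delta_D(z')\ge C\sqrt v$. Let $o$ be the centre of the given ball. Since $\delta_D$ is concave on $D$, we have $\delta_D(z)\ge c(\rho+|z-x|)$ on the segment $[x,o]$. Cover this segment by a chain of balls whose radii are a small multiple of $\rho+|z-x|$. It has $O(\log(2+\ell/\rho))$ links, and each link costs a constant factor. So the walk reaches a ball of radius $c\ell$ around $o$, at a prescribed time smaller than $t/3$, with probability at least $c(\rho/\ell)^C$. The same holds for the reversed walk from $y$. The remaining time is spent near $o$ in a bounded number of links, which contributes $c\ell^{-d}$.
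\end{proof}

We fix one $M$, depending only on $K$ and $h$, that is large enough for all uses of (iii). We choose $y_j\in K_j\cap\ZZ^d$ with $\delta_{K_j}(y_j)\ge\rho_0$ and add these points to $F$. If $x\in K_j$, then $\delta_{K_j}(x+y_j)\ge\rho_0$. By Assumption 3, the walk goes from $x$ to $x+y_j$, or back, in unit time with probability at least $c$, staying in $K_j$ and within distance $C$ of $x$. Combine this with (iii) in $K_j\cap\{|x|<2\sqrt t\}$, and use irreducibility for bounded $t$ and to pass between the points $y_j$. We get
\begin{equation}\label{eq:poly}
q_t^{K\cap\{|x|<C\sqrt t\}}(y,z)\ge(2t)^{-C}\qquad(y,z\in E,\ |y|,|z|\le\sqrt t).
\end{equation}
The same holds with $K_j$ in place of $K$ when $y,z\in K_j$. Letting the reversed walk go from $y_j$ to $y$ first, we deduce from \eqref{eq:DW} that
\begin{equation}\label{eq:unif}
g_t^{*K_j}(y)\le C|y|^Ct^{-p_j/2}.
\end{equation}
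This is a weak form of the uniform tail bound of \cite{Du}.

\subsection{Proof of Theorem \ref{thm:qsd}}

(a) We use survival probabilities of tilted walks, in the spirit of \cite{Du2}. Since $\nabla R$ is a local diffeomorphism at $h$, there is a nonempty open set of $g$ with $-\nabla R(g)\in K_1$ and $g\cdot x>0$ on $\overline K\setminus\{0\}$. For such $g$, consider the walk that steps by $-z$ with probability $e^{g\cdot z}\PP(X=z)/R(g)$. Let $f_g(y)$ be the probability that it never leaves $K$ when started at $y$.

By the law of large numbers, $f_g(ny)\to1$ for $y\in K_1\cap\ZZ^d$. By the Markov property, $\nu(y)=e^{-g\cdot y}f_g(y)$ satisfies $\nu Q=R(g)\nu$. This measure is finite, and its decay in $K_1$ determines $g$. So there are uncountably many QSDs. Any QSD with rate $\lambda$ satisfies $\nu(x)P_t(x,x)\le e^{-\lambda t}\nu(x)$, so $\lambda\le\lambda_*$ by \eqref{eq:tilt} and \eqref{eq:DW}.

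(b) By \eqref{eq:tilt}, $\nu$ has rate $\lambda_*$ exactly when the row vector $V=\nu/\ee$ satisfies $VG=0$ on $E$. By \eqref{eq:poly}, every nonnegative solution grows at most polynomially, so $\sum V\ee<\infty$. Bounded solutions vanish, because $-\hat S$ leaves $K$ almost surely. For the same reason $v_j^*$ is unbounded.

The walk killed outside $K$ is transient, and its Green function is $\sum_n(\GG B)^n\GG$ by \eqref{eq:duh}. Hence the matrix $\GG B$ on $F$ has spectral radius less than one. Put
\[
V_j=\sum_{n\ge0}(\GG B)^nv_j,\qquad V_j^*=\sum_{n\ge0}v_j^*(B\GG)^n .
\]
Then $GV_j=0$ and $V_j^*G=0$ on $E$, so both functions are positive. The difference $V_j^*-v_j^*$ is bounded, since $\GG(z,\cdot)\le\GG(z,z)$.

Conversely, let $V\ge0$ and $VG=0$. By the Riesz decomposition, $V-VB\GG$ is nonnegative and harmonic for the reversed walk in each sector separately. So it equals $\sum_jc_jv_j^*$ with $c_j\ge0$. Then $V-\sum_jc_jV_j^*$ is a bounded solution and vanishes. This proves (b), with $\nu_j$ proportional to $\ee V_j^*$.

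(c) This is the classical argument for subexponential sums \cite{CNW}. Put
\[
\alpha=\min_jp_j+d/2\ge2 .
\]
Fix $x,y$ and work with matrices on $F\cup\{x,y\}$. By \eqref{eq:DW}, $t^\alpha q_t^0$ converges to $a=\sum' v_j\otimes v_j^*$, where the sum runs over the $j$ with minimal $p_j$. Iterating \eqref{eq:duh} writes $q$ as the sum over $n\ge0$ of the time convolutions $q^0*(Bq^0)^{*n}$.

In the $n$-th term one of the $n+1$ time intervals has length at least $t/(n+1)$. Bounding that factor and integrating the others shows that the term is at most $C(n+1)^{\alpha+1}\theta^nt^{-\alpha}$ for some $\theta<1$. For fixed $n$, the term multiplied by $t^\alpha$ converges to $\sum_{i=0}^n(\GG B)^ia(B\GG)^{n-i}$. Therefore
\[
t^\alpha q_t(x,y)\longrightarrow{\sum}'V_j(x)V_j^*(y).
\]
Appending a path from $y$ to $y_1$ and using \eqref{eq:poly} gives, for each fixed $x$,
\begin{equation}\label{eq:dom}
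q_t(x,y)\le C_x|y|^C(1+t)^{-\alpha}\qquad(y\in E,\ t\ge0).
\end{equation}
Now (c) follows from \eqref{eq:tilt} and dominated convergence. Note that \eqref{eq:dom} holds without the hypothesis of (c). \qed

\subsection{The truncated cone}

Let $D_\ell=\{x\in K:h\cdot x<\ell\}=\bigcup_j\ell\Delta_j$. Let $-\eps^j_\ell$ be the Perron--Frobenius eigenvalue of $G$ restricted to $\ell\Delta_j\cap\ZZ^d$, and let $\varphi^j_\ell\ge0$ be a right eigenvector with maximum $1$. Note that $G\varphi^j_\ell\ge-\eps^j_\ell\varphi_\ell^j$ everywhere.

\begin{lemma}\label{lem:eig}
Let $\ell$ be large, $D=\ell\Delta_j$ and $\delta=\delta_D$.

\textup{(a)} $\varphi^j_\ell\le Cg_t^D$ for $t\le\ell^2$. In particular $\varphi^j_\ell\le C(1+\delta)/\ell$, and $\varphi^j_\ell\le C\ell^{-p_j}$ on $F$.

\textup{(b)} $\varphi^j_\ell\ge c(\delta/\ell)^C$ wherever $\delta\ge\rho_0$.

\textup{(c)} $\eps_\ell^j=\Lambda_j\ell^{-2}+O(\ell^{-3})$.
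\end{lemma}

\begin{proof}
We drop the indices. By Lemma \ref{lem:rw}(iii), $q^D_{\ell^2}\one_{D'}\ge c\one_{D'}$ for a ball $D'$ of radius $c\ell$ in the middle of $D$. Hence $0\le\eps\le C\ell^{-2}$, and (a) follows from $\varphi=e^{\eps t}q_t^D\varphi$. The same identity and Lemma \ref{lem:rw}(i) give $1\le C\ell^{-d}\sum\varphi$. So the sum of $\varphi$ over $\{\delta\ge c\ell\}$ is at least $c\ell^d$, and Lemma \ref{lem:rw}(iii) gives (b). A left eigenvector $\varphi^*\ge0$ with maximum $1$ satisfies the corresponding bounds.

For (c), take the principal eigenfunction of $-\mathcal A$ in $\Delta_j$. As $\Delta_j$ is convex, this function is Lipschitz and lies in $H^2(\Delta_j)$ \cite[Theorem 3.2.1.2]{Gr}. Let $\chi(x)$ be its value at $x/\ell$. At points of $D$ with $\delta\le C$ we have $|G\chi-\mathcal A\chi|\le C/\ell$. At the other points we use Taylor's formula, and then the interior gradient estimate for the second derivatives of $\chi$, which solve the same equation as $\chi$:
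\[
|G\chi-\mathcal A\chi|(x)\le C\sup_{|z-x|<\delta(x)/4}|\nabla^3\chi(z)|\le \frac{C}{\delta(x)^{d+1}}\int_{|z-x|<\delta(x)/2}|\nabla^2\chi(z)|\,dz .
\]
Multiply by $\varphi^*\le C(1+\delta)/\ell$ and sum over $D\cap\ZZ^d$. Each $z$ lies in $O(\delta(z)^d)$ of the balls, so
\[
|\eps-\Lambda_j\ell^{-2}|\sum\varphi^*\chi\le C\ell^{d-3}+\frac C\ell\int_D|\nabla^2\chi|\le C\ell^{d-3}.
\]
Finally, $\sum\varphi^*\chi\ge c\ell^d$ by (b).
\end{proof}

From now on $N$ is large, and we use the scales
\[
L=\log N,\qquad u=(\log L)^2,\qquad w=u^2,\qquad s=\lfloor L^2/w^2\rfloor .
\]
The letter $\vartheta$ stands for a bound of the form $Ce^{-cw^2}$. By Bernstein's inequality, $\hat S$ travels a distance $cL$ by time $s$ with probability at most $\vartheta$. Put
\[
\Phi_\ell=\sum_jL^{-p_j-d}\varphi^j_\ell .
\]

\begin{lemma}\label{lem:comp}
The following bounds hold on $E$, for $L/2\le\ell'\le\ell\le2L$.

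\textup{(a)} $g^{\ell\Delta_j}_{s/6}\le w^C\varphi^j_\ell+\vartheta$. Hence $\varphi^j_{\ell'}\le w^C\varphi^j_\ell+\vartheta$ and $\varphi^j_\ell(y_j)\ge w^{-C}L^{-p_j}$.

\textup{(b)} $q_{L^2}^{D_\ell}\ee\ge w^{-C}\Phi_\ell-\vartheta$.

\textup{(c)} $(q_t-q_t^{D_\ell})\ee\le\vartheta$ for $t\le s$.

\textup{(d)} $q_t^{\ell\Delta_j}\ee\le w^CL^{-p_j-d}\varphi_\ell^j+\vartheta$ for $s/2\le t\le s$.

\textup{(e)} $q_s^{D_\ell}\ee\le w^Cq_s^{D_\ell}\Phi_\ell+\vartheta$.
\end{lemma}

\begin{proof}
(a) Call $z$ \emph{deep} if $\delta_{\ell\Delta_j}(z)\ge L/w^2$. Let $\pi(x)$ be the probability of reaching a deep point from $x$ by time $s/6$ without leaving $\ell\Delta_j$. Lemma \ref{lem:rw}(ii) gives $g^{\ell\Delta_j}_{s/6}\le\pi+\vartheta$. Optional stopping and Lemma \ref{lem:eig}(b) give $\varphi^j_\ell\ge w^{-C}\pi$. The two consequences follow from Lemma \ref{lem:eig}(a) and \eqref{eq:DW}.

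(b) We have $\pi\ge c\varphi^j_\ell-\vartheta$. In the same way, by \eqref{eq:DW}, the reversed walk from $y_j$ reaches a deep point by time $s/6$ with probability at least $cL^{-p_j}$. Between deep points the kernel is at least $w^{-C}L^{-d}$ at all times in $[L^2/2,L^2]$. Apply the strong Markov property first to the reversed walk and then to the walk. This gives $q_{L^2}^{\ell\Delta_j}(x,y_j)\ge w^{-C}L^{-p_j-d}\pi(x)$.

(c) A path that visits a height of at least $\ell$ either travels a distance $cL$ or ends at a point where $\ee\le e^{-L/4}$.

(d) By Lemma \ref{lem:rw}(i) and \eqref{eq:unif}, the left side is at most $Cs^{-(p_j+d)/2}g^{\ell\Delta_j}_{s/6}$. Now use (a).

(e) Let $x\in\ell\Delta_j$, and let $\pi'(x)$ be the probability of changing sector by time $s/2$ without leaving $D_\ell$. Decompose at the first change of sector. Using $B1\le C\ee$, \eqref{eq:dom} and (d), we get
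\begin{align*}
q_s^{D_\ell}\ee(x)&\le C\sup_{s/2\le t\le s}q_t^{\ell\Delta_j}\ee(x)+Cs^{-\alpha}\pi'(x)\\
&\le w^C\bigl(\Phi_\ell(x)+L^{-2\alpha}\pi'(x)\bigr)+\vartheta .
\end{align*}
On the other hand, $q_t^{D_\ell}\Phi_\ell\ge\Phi_\ell/2$ for $t\le s$. After a change of sector the walk can reach any $y_i$ in unit time with probability at least $c$. So, by (a),
\[
q_s^{D_\ell}\Phi_\ell(x)\ge c\,\pi'(x)\max_i\Phi_\ell(y_i)\ge w^{-C}L^{-2\alpha}\pi'(x).\qedhere
\]
\end{proof}

\subsection{Ergodicity and a rough bound on the cloud}

Let $\xi_t$ be the counting measure of the $N$ particles, and put
\[
r_t=\frac{\xi_t(\kappa)}{N-1},\quad A_t=\int_0^t(r_v-\lambda_*)\,dv,\quad W_t(f)=\xi_t(f/\ee),\quad Z_t=W_t(1).
\]
Thus $W_t$ is the measure that gives a particle at $x$ the weight $e^{h\cdot x}$. We have $W_t(\ee)=N\le Z_t$ and $|A_t'|\le2$.

For a process $Y$, let $\LL Y$ and $\langle Y\rangle'$ be the time derivatives of its compensator and of its predictable quadratic variation. Summing over the possible jumps gives
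\[
\LL\xi(\psi)=\xi(Q\psi-\psi)+r\,\xi(\psi)-\xi(\kappa\psi)/(N-1).
\]
Hence, for $f\ge0$ and $\psi=f/\ee$,
\begin{gather}
-\frac{W(f)}{N-1}\le\LL W(f)-W(Gf)-(r-\lambda_*)W(f)\le0,\label{eq:gen}\\
\langle W(f)\rangle'\le\xi(Q\psi^2+3\psi^2).\label{eq:qv}
\end{gather}
For \eqref{eq:qv} we used $(\psi(y)-\psi(x))^2\le\psi(y)^2+\psi(x)^2$ and $r\le2$. Also, if $Y>0$ and the jumps of $Y$ have size at most $Y/2$, then
\begin{equation}\label{eq:recip}
\LL(1/Y)\le-\LL Y/Y^2+2\langle Y\rangle'/Y^3 .
\end{equation}

\begin{lemma}\label{lem:mom}
Let the initial configuration be arbitrary, $t\le L^2$ and $0\le f\le1$.

\textup{(a)} $e^{-A}Z$ is a supermartingale, and $\EE e^{-A_t}W_t(f)\le W_0(q_tf)$.

\textup{(b)} For $D\subset D_\ell$ and $\beta,\gamma>0$,
\[
\PP\Bigl(e^{-A_t}W_t(f)<e^{-\frac t{N-1}}W_0(q_t^Df)-\gamma,\ \min_{v\le t}A_v\ge-\beta\Bigr)\le \frac{Cte^{\ell+\beta}Z_0}{\gamma^2}.
\]

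\textup{(c)} $\EE e^{A_t}\le L^C$.
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{eq:gen}, applied to $1$ and to $q_{t-v}f$.

(b) By \eqref{eq:gen}, $e^{-A_v+v/(N-1)}W_v(q^D_{t-v}f)$ is a submartingale on $[0,t]$. By \eqref{eq:qv}, its quadratic variation grows at rate at most $Ce^{\ell-2A_v}Z_v$. Stop it when $A$ falls below $-\beta$. By (a), the martingale part then has variance at most $Cte^{\ell+\beta}Z_0$. Now apply Chebyshev's inequality.

(c) Let $\ell=L/3$ and $k^j_v(x)=e^{h\cdot x}q_v^{\ell\Delta_j}(x,y_j)$. Put
\[
\psi_v=P_1\sum_j\ \sum_{z\in\overline{K_j}\cap\ZZ^d}k^j_v(\cdot-z).
\]
Since $z+K_j\subset K_j$, each translate satisfies $\partial_vk\le(Q-I+\lambda_*)k$ on $E$. Hence so does $\psi$. At any point at most $CL^d$ translates are nonzero, so $\psi_v\le L^CN^{1/3}$. Also $\psi_0\le C$.

For $x\in K_j$ and $v\le L^2$, the term $z=x$ gives
\[
\psi_v(x)\ge P_1(x,x+y_j)\,k^j_v(y_j)\ge L^{-C}.
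\]
The last bound is trivial for bounded $v$. Otherwise it follows by cutting $[0,v]$ into a large fixed number of pieces and using \eqref{eq:poly}.

Thus $Y_v=\xi_v(\psi_{t-v})$ satisfies $Y\ge NL^{-C}$, $\langle Y\rangle'\le L^CN^{5/3}$ and $\LL Y\ge(r-\lambda_*-\frac1{N-1})Y$. By \eqref{eq:recip}, $\exp(A_v-vN^{-1/4})/Y_v$ is a supermartingale. Since $Y_t\le CN$, this proves (c).
\end{proof}

By (a), (c), the Markov property and a union bound over integer times,
\begin{equation}\label{eq:up}
\PP\Bigl(\sup_{t\le2L^2}A_t>\beta\Bigr)\le L^Ce^{-\beta},\qquad
\PP\Bigl(\sup_{t\le2L^2}Z_t>e^\beta Z_0\Bigr)\le L^Ce^{-\beta/2}.
\end{equation}

\begin{prop}\label{prop:erg}
For large $N$ the system is positive recurrent. Under its stationary law, $\PP(Z>Ne^\beta)\le Ce^{-\beta/u}$ for all $\beta>0$.
\end{prop}

\begin{proof}
Suppose that $Z_0\ge Ne^{100u}$. We claim that with probability $1-o(1)$, uniformly in the configuration, $Z$ falls below $e^{-2u}Z_0$ by time $2L^2$. The idea is that otherwise the cloud would produce more than $N$ particles.

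Let $\zeta$ be the first time at which $|\log(Z_t/Z_0)|>2u$ or $|A_t|>3u$. By \eqref{eq:up}, it has probability $o(1)$ that $Z_t>e^{2u}Z_0$ or $A_t>3u$ for some $t\le2L^2$. If $A_t<-3u$ while $Z_t\ge e^{-2u}Z_0$, then $e^{-A_t}Z_t\ge e^uZ_0$, which has probability at most $e^{-u}$. So it suffices to show that $\PP(\zeta>2L^2)=o(1)$.

Put $a=\log Z_0$ and $b=\max(a-2L,0)$. The slab
\[
\Sigma=\{x\in K:b<h\cdot x<a-30u\}
\]
covers a range of heights of length between $L$ and $2L$. Let
\[
I=\{\delta_\Sigma\ge\rho_0\},\qquad J=\{0<\delta_{D_{a+3u}}\le Cu\}.
\]
Before $\zeta$ all particles are in $D_{a+3u}$. If $C$ is large, those outside $I\cup J$ have height at most $b+\rho_0|h|$. Their total weight is at most $CNe^b\le e^{-9u}Z_0$. Let $\sigma$ be the first time at which $W_t(I)\ge e^{-9u}Z_0$.

\emph{Step 1: the weight does not stay in $J$.} Consider $Y_t=e^{-A_t}W_t(g^J_{L^2-t})$. By Lemma \ref{lem:rw}(ii), $Y_0\le Ce^{-cL^2/u^2}Z_0$. Before $\sigma\wedge\zeta$, \eqref{eq:gen} gives
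\[
\LL Y\le e^{-A}W(E\setminus J)\le2e^{-6u}Z_0 .
\]
If $\sigma\wedge\zeta>L^2$, then $Y_{L^2}\ge e^{-5u}Z_0/2$. By Markov's inequality, $\PP(\sigma\wedge\zeta>L^2)=o(1)$.

\emph{Step 2: weight in $I$ creates too many particles.} Let $f=e^b\ee\one_\Sigma\le1$. For $x\in I\cap K_j$ put $x'=bx/(h\cdot x)$. The convex set $\Sigma\cap K_j\cap\{|z-x|<CL\}$ contains $x'+L\Delta_j$. In particular it contains a lattice point of height at most $b+C$ at distance at least $\rho_0$ from its boundary. Lemma \ref{lem:rw}(iii) therefore gives $q^\Sigma_{L^2}f\ge L^{-C}$ on $I$.

On $\{\sigma\le L^2,\sigma<\zeta\}$, apply Lemma \ref{lem:mom}(b) from time $\sigma$, with $D=\Sigma$, $t=L^2$, $\ell=a-30u$, $\beta=6u$ and $\gamma=e^{-10u}Z_0$. The exceptional probability is at most $CL^2e^{-2u}$. Outside the exceptional event, $\zeta>2L^2$ would imply
\[
Ne^b\ge W_{\sigma+L^2}(f)\ge e^{-16u}Z_0 .
\]
This is false both for $b=0$ and for $b=a-2L$. The claim is proved.

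\emph{Step 3: a Lyapunov function.} By the claim and by \eqref{eq:up}, applied from the time of the fall, $Z_{2L^2}\le e^{-u}Z_0$ with probability $1-o(1)$. Put $\mathcal V=(Z/N)^{1/u}$. By \eqref{eq:up}, $\EE(\mathcal V_{2L^2}/\mathcal V_0)^2\le C$ from every configuration. Treating the cases $\mathcal V_0\ge e^{100}$ and $\mathcal V_0<e^{100}$ separately, we obtain
\[
\EE\mathcal V_{2L^2}\le\tfrac12\mathcal V_0+C .
\]
The chain is irreducible and $\mathcal V$ has finite sublevel sets. Foster's criterion gives positive recurrence, and $\EE\mathcal V\le C$ under the stationary law.
\end{proof}

\subsection{The stationary cloud}

We say that an event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(L^{-n})$ for every $n$. Assume \eqref{eq:winner}, and put
\begin{gather*}
p=p_1,\quad\eps_\ell=\eps^1_\ell,\quad\ell_-=L-20w,\quad\ell_+=L+2w,\quad\eps_\pm=\eps_{\ell_\pm},\\
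U_t=L^{-p-d}W_t(\varphi^1_{\ell_-}).
\end{gather*}
By Lemma \ref{lem:eig}(c), $|\eps_--\eps_+|\le CwL^{-3}$.

We first record that the cloud evolves almost deterministically below $\ell_-$. Start from any configuration with $Z_0\le Ne^w$. Since $Z\ge N$, Lemma \ref{lem:mom}(a) gives $\PP(\inf A<-2w)\le e^{-w}$. So by Lemma \ref{lem:mom}(b), for $t\le L^2$ and $0\le f\le1$,
\begin{equation}\label{eq:low}
e^{-A_t}W_t(f)\ge W_0\bigl(q_t^{D_{\ell_-}}f\bigr)-Ne^{-5w}
\end{equation}
with probability at least $1-2e^{-w}$.

Now let $t\le s$ and $0\le f\le\ee$. Write $Y=e^{-A_t}W_t(f)$ and $m=W_0(q_tf)$. Then $\EE Y\le m$, and so \eqref{eq:low} and Lemma \ref{lem:comp}(c) give
\[
\EE|Y-m|\le2\EE(m-Y)^+\le4Ne^{-5w}+4e^{-w}m .
\]
Hence $|Y-m|\le e^{-w/2}m+Ne^{-4w}$ w.o.p. Also $A_t\le w$ w.o.p., by \eqref{eq:up}. We use this first for $f=\ee$, where $Y=Ne^{-A_t}$, and then for general $f$. The result is that w.o.p.
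\begin{equation}\label{eq:two}
|e^{-A_t}W_t(f)-W_0(q_tf)|\le Ne^{-A_t}/L .
\end{equation}

From here on the system is stationary and indexed by $t\in\RR$.

\begin{lemma}\label{lem:omega}
W.o.p.\ the following hold for all real $t$ and integers $n$ with $-L^4\le n\le t\le L^4$:
\begin{gather}
Z_t\le Ne^w,\qquad N\le w^CW_t(\Phi_{\ell_-}),\label{eq:o1}\\
U_n\ge Ne^{-4w},\qquad e^{-A_t+\eps_-t}U_t\ge c\,e^{-A_n+\eps_-n}U_n,\label{eq:o2}\\
e^{-A_n}U_n\le w^CNe^{-A_{n+L^2}}.\label{eq:o3}
\end{gather}
\end{lemma}

\begin{proof}
The bound on $Z$ follows from Proposition \ref{prop:erg} and \eqref{eq:up}. So \eqref{eq:low} and \eqref{eq:two} can be used from any starting time in the range. By stationarity, a property of the configuration that holds w.o.p.\ at one time holds w.o.p.\ at all integer times in the range.

By \eqref{eq:two}, Lemma \ref{lem:comp}(c),(e) and \eqref{eq:low}, w.o.p.
\[
Ne^{-A_s}\le2W_0(q_s\ee)\le w^C\bigl(e^{-A_s}W_s(\Phi_{\ell_-})+Ne^{-5w}\bigr).
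\]
As $A_s\le w$, this gives \eqref{eq:o1} at integer times.

Write $\varphi=\varphi^1_{\ell_-}$. If $Z_0\le Ne^w$, at least $N/2$ particles have height at most $2w$. For $t=w^3$, \eqref{eq:poly} and $\varphi(y_1)\ge L^{-C}$ then give $W_0(q_t^{D_{\ell_-}}\varphi)\ge NL^{-C}$. By \eqref{eq:low} and $A_t\ge-2w$, we get $W_t(\varphi)\ge Ne^{-3w}$ w.o.p. This gives the first bound in \eqref{eq:o2}. Now \eqref{eq:low} over a unit interval yields
\[
e^{-(A_{n+1}-A_n)+\eps_-}U_{n+1}\ge(1-e^{-w})U_n ,
\]
and multiplying these inequalities gives the second bound at integer times. Inequality \eqref{eq:o3} follows from \eqref{eq:low} with $f=\ee$ and Lemma \ref{lem:comp}(b).

It remains to pass to real $t$. Let $f$ be $\varphi$ or $\Phi_{\ell_-}$. Then $W_n(f)\ge Ne^{-3w}$, and each particle contributes at most $Ne^{-20w}$ to it. The particles attempt no step during $[n,n+1]$ independently, each with probability $e^{-1}$. By Chebyshev's inequality, w.o.p.\ $W_t(f)\ge W_n(f)/3$ throughout $[n,n+1]$.
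\end{proof}

Let $\Omega$ be the event of Lemma \ref{lem:omega}. Let $\Omega_t\supset\Omega$ be the event that \eqref{eq:o1} and \eqref{eq:o2} hold up to time $t$.

We next build a supermartingale that controls all sectors at once. For $\ell\in[\ell_-,\ell_+]$ put
\[
H^\ell_t=L^{-p-d}W_t(\varphi^1_\ell)+\sqrt L\sum_{j\ge2}L^{-p_j-d}W_t(\varphi^j_{\ell_+}),\qquad H_t=H_t^{\ell_+}.
\]
The factor $\sqrt L$ will show that the sectors $j\ge2$ are negligible. By Lemma \ref{lem:comp}(a), \eqref{eq:o1} implies
\begin{equation}\label{eq:NH}
N+U_t\le w^CH^\ell_t,\qquad H_t^\ell\le Ne^w .
\end{equation}
Let $\sigma_\ell$ be the first time $t\ge0$ at which \eqref{eq:o1} fails or a particle in $K_1$ has height at least $\ell$. Before $\sigma_\ell$ all particles are in $D_{\ell_+}$.

If $f\ge0$ is supported in $K_j$, the particles of the other sectors contribute at most $CN\max_Ff$ to $W(Gf)$. By Lemma \ref{lem:eig}(a) and \eqref{eq:NH}, such terms add to $\LL H^\ell$ at most
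\[
CN\sqrt L\,L^{-2\alpha}\le w^CL^{-7/2}H^\ell\le L^{-3}H^\ell .
\]
By \eqref{eq:winner} and Lemma \ref{lem:eig}(c), $\eps^j_{\ell_+}\ge\eps_\ell+cL^{-2}$ for $j\ge2$. So \eqref{eq:gen} shows that
\begin{equation}\label{eq:super}
e^{-A_t+(\eps_\ell-L^{-3})t}H^\ell_t,\ \text{stopped at }\sigma_\ell,\text{ is a supermartingale.}
\end{equation}

The next lemma says that the random part of the cloud, which is controlled only by first moments, is not much larger than the deterministic part $U$. Let $J^{\rm top}=\{x\in K_1:\ell_-\le h\cdot x<\ell_+\}$.

\begin{lemma}\label{lem:contr}
For $0\le t\le L^4$,
\[
\EE[H_t/U_t;\Omega]\le w^C,\qquad\EE[W_t(J^{\rm top})/U_t;\Omega]\le w^CL^{p+d-2}.
\]
\end{lemma}

\begin{proof}
Let $t_1=\lceil L^2\log L\rceil$ and first take $t\in[t_1,2t_1]$. For a fixed initial configuration satisfying \eqref{eq:o1}, put
\[
\mathcal E(f)=\EE\bigl[e^{-A_t+\eps_+t}W_t(f);\ \sigma_{\ell_+}>t\bigr].
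\]
Let $f\ge0$ be supported in $D=\ell_+\Delta_j$. Before $\sigma_{\ell_+}$, the compensator of $e^{-A_v}W_v(q^D_{t-v}f)$ grows at rate at most $CNe^{-A_v}\max_Fq^D_{t-v}f$. By \eqref{eq:NH} and \eqref{eq:super}, $\EE[Ne^{-A_v};\sigma_{\ell_+}>v]\le w^Ce^{-\eps_+v}H_0$. Hence
\begin{equation}\label{eq:source}
\mathcal E(f)\le e^{\eps_+t}W_0(q_t^Df)+w^CH_0\int_0^te^{\eps_+v}\max_Fq_v^Df\,dv .
\end{equation}
For $j\ge2$ this gives
\begin{equation}\label{eq:losers}
\mathcal E\bigl(\sqrt L\,L^{-p_j-d}\varphi^j_{\ell_+}\bigr)\le(L^{-c}+w^CL^{-3/2})H_0 .
\end{equation}

Now let $j=1$, and let $J_\rho=\{0<\delta_D\le\rho\}$ with $1\le\rho\le L$. Lemma \ref{lem:rw}(i) gives $q^D_{L^2}\one_{J_\rho}\le C(\rho/L)^2g^D_{L^2/3}$. By Lemma \ref{lem:comp}(a) and the semigroup property,
\[
e^{\eps_+v}q_v^D\one_{J_\rho}\le w^C(\rho/L)^2(\varphi^1_{\ell_+}+\vartheta)\qquad(L^2\le v\le2t_1).
\]
By Lemma \ref{lem:rw}(ii), $\int_0^{L^2}\max_Fq_v^D\one_{J_\rho}\,dv\le C\rho L$. Since $p+d\ge3$, \eqref{eq:source} yields
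\begin{equation}\label{eq:layer}
\mathcal E(L^{-p-d}\one_{J_\rho})\le w^C(\rho/L)^2H_0 .
\end{equation}

Choose $\rho=Lw^{-C'}$ with $C'$ so large that the right side is at most $H_0/w$. By Lemma \ref{lem:eig}(b), $\varphi^1_{\ell_+}\le\one_{J_\rho}+w^C\varphi^1_{\ell_-}$. So \eqref{eq:losers} and \eqref{eq:layer} show that
\[
H_t\le w^CU_t+W_t(f_0),\qquad\text{where }f_0\ge0\text{ and }\mathcal E(f_0)\le2H_0/w .
\]

We return to the stationary system and put $a(t)=\EE[H_t/U_t;\Omega_t]$. For integers $n$, bound the denominator $U_{n+t}$ from below by \eqref{eq:o2} and use the Markov property at time $n$. Since $|\eps_--\eps_+|t_1\to0$, we obtain
\[
a(n+t)\le w^C+\tfrac12a(n)\qquad(t_1\le t\le2t_1).
\]
Also $a(n)\le e^{5w}$, by \eqref{eq:NH} and \eqref{eq:o2}. After $\lceil10w\rceil$ iterations this starting value is forgotten. So $a(t)\le w^C$ for $-2t_1\le t\le L^4$, which is the first claim. The second follows from one more step of the same kind, using \eqref{eq:layer} with $\rho=Cw$.
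\end{proof}

\begin{lemma}\label{lem:block}
Let $T=L^3w$. With probability at least $1-C/w$, both $U_t$ and $H_t$ lie in $[w^{-C}N,w^CN]$ for all $t\in[0,T+1]$, and $|A_t|\le C\log w$ for all $t\in[0,L^2]$.
\end{lemma}

\begin{proof}
Let $T_0=L^3/w$ and $\tilde A_t=A_t-\eps_-t$. Note that $|\eps_--\eps_+|T_0\le C$. By Lemma \ref{lem:contr} and the maximal inequality for \eqref{eq:super}, with probability at least $1-Cw^{-3}$ the event $\Omega$ holds and
\[
H_t\le w^Ce^{\tilde A_t}U_0\qquad(0\le t\le T_0).
\]
By \eqref{eq:o2}, $e^{\tilde A_t}U_0\le CU_t$. For $t\ge L^2$, \eqref{eq:o2} and \eqref{eq:o3} with $n=\lfloor t-L^2\rfloor$ give $e^{\tilde A_t}U_0\le w^CN$. Together with \eqref{eq:NH}, this shows that the four quantities $N$, $U_t$, $H_t$ and $e^{\tilde A_t}U_0$ agree up to factors $w^C$ on $[L^2,T_0]$. In particular, $\tilde A$ varies by at most $C\log w$ there. Now cover $[0,T+1]$ by $O(w^2)$ translates of this interval, the first starting at $0$, and use stationarity.
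\end{proof}

\subsection{Proof of Theorem \ref{thm:sel}}

Positive recurrence is part of Proposition \ref{prop:erg}. Put
\[
\eta_t(y)=\sum_xW_0(x)q_t(x,y),\qquad n(t)=\sum_y\eta_t(y)\ee(y).
\]
These quantities depend only on the configuration at time $0$. By \eqref{eq:two}, for each fixed $y$,
\begin{equation}\label{eq:emp}
\xi_s(y)/N-\ee(y)\eta_s(y)/n(s)\longrightarrow0\quad\text{in probability}.
\end{equation}
By \eqref{eq:two} at integer times, Lemma \ref{lem:block} and the inequality $\eta_{t+v}\ge e^{-v}\eta_t$, with probability tending to one
\begin{equation}\label{eq:typ}
Z_0\le Ne^w,\qquad H_0\le w^CN,\qquad w^{-C}N\le n(t)\le w^CN\quad(0\le t\le s).
\end{equation}
Take any sequence of configurations satisfying \eqref{eq:typ}, with $N\to\infty$. We show that $\ee\eta_s/n(s)\to\nu_1$ pointwise. Since $\xi_s/N$ has the law of $m^N$ and $\nu_1$ is a probability, the theorem then follows from \eqref{eq:emp}.

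\emph{Limit points are QSDs with rate $\lambda_*$.} The kernel $q_t$ is a mixture of the powers of one substochastic matrix, with Poisson weights of mean $R(h)t$. Let $|t-s|\le\sqrt L$. For indices within $w\sqrt s$ of $R(h)s$, the logarithmic time derivative of the weight is $O(w/\sqrt s)=O(w^2/L)$. The other weights and their derivatives sum to at most $\vartheta$. Since $\vartheta Z_0=o(n(s))$, we have, uniformly in $y$ and in $|t-s|\le\sqrt L$,
\begin{equation}\label{eq:slow}
|\eta_t(y)-\eta_s(y)|+|(\eta_sG)(y)|=o\bigl(\eta_s(y)+n(s)\bigr).
\end{equation}

For $|y|\le L^{1/4}$, append a path from $y$ to $y_1$. Then \eqref{eq:poly} and \eqref{eq:slow} give $\eta_s(y)\le C|y|^Cn(s)$. The points with $|y|>L^{1/4}$ contribute at most $Z_0e^{-cL^{1/4}}=o(n(s))$ to $n(s)$. Hence the sequence $\eta_s/n(s)$ is relatively compact for pointwise convergence, and every limit point $V$ satisfies $\sum V\ee=1$. By \eqref{eq:slow}, $VG=0$ on $E$. So $\ee V$ is a QSD with rate $\lambda_*$.

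\emph{Identification.} Fix a lattice point $y\in K_j$ with $j\ge2$. By \eqref{eq:duh},
\[
\eta_s(y)=\sum_xW_0(x)q_s^{K_j}(x,y)+\int_0^s(\eta_{s-v}Bq^0_v)(y)\,dv .
\]
By Lemma \ref{lem:comp}(c),(d), the first term is at most
\[
C_y\bigl(w^CL^{-1/2}H_0+\vartheta Z_0\bigr)=o(n(s)).
\]
By \eqref{eq:dom} and \eqref{eq:typ}, the integral over $v\ge\sqrt L$ is at most $C_yw^CNL^{-1/2}=o(n(s))$. By \eqref{eq:slow}, the integral over $v\le\sqrt L$ is at most
\[
Cn(s)\max_{z\in F}\GG(z,y)\le Cn(s),
\]
where $C$ does not depend on $y$. So $V$ is bounded outside $K_1$, and $\ee V=\nu_1$ by Theorem \ref{thm:qsd}(b). \qed

\subsection{Proof of Theorem \ref{thm:rate}}

By stationarity,
\begin{equation}\label{eq:mean}
\EE A_T=T\Bigl(\frac{N}{N-1}\lambda_N-\lambda_*\Bigr).
\end{equation}
Put $L_*=L+(d+p+1)\log L$, so that $e^{L_*}=NL^{p+d+1}$. Let
\[
\ell'=L_*-C_1\log w,\qquad\ell''=L_*+C_1\log w,
\]
where $C_1$ is a large constant. The exponents in the factors $w^C$ below do not depend on $C_1$. Let $\Omega'$ be the intersection of $\Omega$ with the event of Lemma \ref{lem:block}. Then $\PP(\Omega')\ge1-C/w$, and by Lemma \ref{lem:contr}
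\begin{equation}\label{eq:top}
\EE[W_t(J^{\rm top});\Omega']\le w^CNL^{p+d-2}\qquad(0\le t\le T+1).
\end{equation}

\emph{Lower bounds on $A_T$.} For each $\ell\in[\ell_-,\ell_+]$, it follows from \eqref{eq:super}, \eqref{eq:NH} and Markov's inequality that w.o.p.
\begin{equation}\label{eq:Alow}
\sigma_\ell>T\quad\Longrightarrow\quad A_T\ge\eps_\ell T-Cw .
\end{equation}
On $\Omega$ we have $\sigma_{\ell_+}>T$. Next consider the level $\ell''$. By \eqref{eq:top}, the expected number on $\Omega'$ of particles of $K_1$ with height at least $\ell''$ at a given time is at most
\[
e^{-\ell''}w^CNL^{p+d-2}=w^{C-C_1}L^{-3}.
\]
A particle that reaches this height stays in place until the next integer time with probability at least $e^{-1}$. Summing over integer times gives $\PP(\sigma_{\ell''}\le T)\le C/w$ if $C_1$ is large.

\emph{Upper bounds on $A_T$.} On $\Omega$, \eqref{eq:o1} and \eqref{eq:o2} give $A_T\le\eps_-T+Cw$. To improve this, let $\psi=\varphi^1_{\ell'}/\ee$ and $Y_t=\xi_t(\psi)$. By Lemma \ref{lem:comp}(a), on $\Omega'$ we have
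\[
Y_t\ge Y_*:=w^{-C}NL^{p+d}\qquad(0\le t\le T).
\]
By Lemma \ref{lem:eig}(a), $\varphi^1_{\ell'}(x)\le C(1+\ell'-h\cdot x)/L$ on its support. Hence
\[
\psi\le Ce^{\ell'}/L,\qquad\ee\psi^2\le Ce^{\ell'}/L^2 .
\]
For large $C_1$ the jumps of $Y$ are therefore at most $Y_*/2$. Put $\Xi=\xi(Q\psi^2+3\psi^2)/Y_*^2$. By \eqref{eq:gen}--\eqref{eq:recip}, on $\{Y_0\ge Y_*\}$ the process
\begin{equation}\label{eq:last}
\frac{Y_0}{Y_t}\exp\Bigl(A_t-\eps_{\ell'}t-\frac t{N-1}-2\int_0^t\Xi_v\,dv\Bigr),
\end{equation}
stopped when $Y$ falls below $Y_*$, is a supermartingale.

Separating the particles above and below height $\ell_-$ gives
\[
\Xi\le CY_*^{-2}\bigl(e^{\ell'}L^{-2}W(J^{\rm top})+e^{\ell_-}Z\bigr).
\]
By \eqref{eq:top} and \eqref{eq:o1}, $\EE[\Xi_t;\Omega']\le w^{C-C_1}L^{-3}$. So, for large $C_1$, the following has probability at least $1-C/w$: the event $\Omega'$ holds, $\int_0^T\Xi_v\,dv\le1$, and \eqref{eq:last} is at most $w$ at time $T$. Since $Y_T/Y_0\le e^w$ on $\Omega'$, we then have $A_T\le\eps_{\ell'}T+Cw$.

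\emph{Conclusion.} We have shown that
\begin{align*}
\eps_{\ell''}T-Cw&\le A_T\le\eps_{\ell'}T+Cw&&\text{with probability at least }1-C/w,\\
\eps_+T-Cw&\le A_T\le\eps_-T+Cw&&\text{w.o.p.}
\end{align*}
The second interval contains the first and has length $O(w^2)$. Moreover, $|A_T|\le2T$ always. Therefore
\[
\eps_{\ell''}T-Cw\le\EE A_T\le\eps_{\ell'}T+Cw .
\]
Divide by $T=L^3w$ and use \eqref{eq:mean} and Lemma \ref{lem:eig}(c). This gives
\[
\lambda_N-\lambda_*=\frac{\Lambda_1}{L_*^2}+O\Bigl(\frac{\log w}{L^3}\Bigr).
\]
Since $\log w=4\log\log\log N$, the theorem follows. \qed

\end{document}
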